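# Global stability for nonlinear optics in biaxial crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove small data global existence and scattering for the quasilinear Maxwell equations with cubic (Kerr) nonlinearity in an arbitrary crystal, including the biaxial case. In that case the solutions decay like $t^{-1/2}$, and we show that this rate is attained. We also show that any quadratic susceptibility destroys stability. Thus a lossless biaxial crystal without magnetoelectric coupling is nonlinearly stable if and only if its quadratic susceptibility vanishes. The main tools are two new dispersive estimates for linear crystal optics.

## 1. Introduction

In a homogeneous lossless medium with instantaneous response, the field $U=(D,B):\mathbb R^{1+3}\to\mathbb R^6$ satisfies

$$
\partial_tD=\operatorname{curl}H,\quad \partial_tB=-\operatorname{curl}E,\quad \operatorname{div}D=\operatorname{div}B=0,\quad (E,H)=\nabla\mathcal W(U). \tag{1}
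$$

The energy density $\mathcal W$ is smooth near $0$, and

$$
\mathcal W(U)=\tfrac12D\cdot\varepsilon^{-1}D+\tfrac12B\cdot\mu^{-1}B+\mathcal W_3(U)+O(|U|^4).
$$

Here $\varepsilon,\mu$ are symmetric positive definite matrices, and $\mathcal W_3$ is a cubic form encoding the quadratic susceptibility. The Kerr law $D=\varepsilon E+\chi^{(3)}(E,E,E)$, $B=\mu H$, with $\chi^{(3)}$ a symmetric tensor, has $\mathcal W_3=0$. The crystal is *isotropic*, *uniaxial* or *biaxial* according as $\varepsilon^{-1}\mu$ has one, two or three distinct eigenvalues.

### Previous results

Liess [L2] proved that linear waves in a biaxial crystal satisfy an $L^1\to L^\infty$ estimate with rate $t^{-1/2}$. He obtained global small solutions for nonlinearities vanishing to higher order [L1]. At this rate the classical iteration [Str, KP] requires order at least four, which excludes the Kerr law. The uniaxial system was studied by Lucente and Ziliotti [LZ].

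For biaxial media, Schippa and Schnaubelt [SS] proved improved local well-posedness, and Strichartz estimates in the range of the two-dimensional wave equation. Mandel and Schippa [MS] treated the time-harmonic problem.

Anderson [A], Wang [W], and Klainerman and Wang [KW] proved global existence for model systems of linearly decoupled anisotropic wave equations. The paper [KW] treats cubic semilinear systems and names biaxial crystal optics as the more difficult and important problem. To our knowledge, global existence for (1) in a biaxial crystal with cubic nonlinearity has remained open.

### New results

Let $S(t)$ be the linear propagator, defined in (5), and let $\langle t\rangle=(1+t^2)^{1/2}$.

**Theorem A (global existence).** *Let $\varepsilon,\mu$ be arbitrary and $\mathcal W_3=0$. There are $\delta_0,C>0$ with the following property. If $U_0$ is divergence free and*

$$\delta:=\|U_0\|_{H^{12}}+\|U_0\|_{W^{3,5/4}}\le\delta_0,$$

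*then (1) has a unique solution $U\in C(\mathbb R;H^{12})\cap C^1(\mathbb R;H^{11})$ with $U(0)=U_0$. It satisfies*

$$
\langle t\rangle^{1/2}\|U(t)\|_{W^{1,\infty}}+\langle t\rangle^{3/8}\|U(t)\|_{W^{2,4}}+\langle t\rangle^{-C\delta^2}\|U(t)\|_{H^{12}}\le C\delta ,
$$

*and $S(-t)U(t)$ converges in $H^{11}$ as $t\to\pm\infty$.*

Smallness in $H^{12}\cap L^1$ suffices, by interpolation. No weights are needed, and no null condition is imposed on the cubic terms.

**Theorem B (instability).** *Let the crystal be biaxial, and let $\mathcal W_3=T_e(D)+T_m(B)\not\equiv0$. There are $c_*,C>0$ and a divergence free $f\in C_c^\infty$ such that the following holds for all small $\delta>0$. If $U\in C([0,T];H^3)\cap C^1([0,T];H^2)$ solves (1) with $U(0)=\delta f$ and $\sup|U|\le c_*$, then $T\le e^{C/\delta}$.*

Call the zero state *stable* if, for each $c>0$, all sufficiently small data in the sense of Theorem A give global solutions with $\sup|U|\le c$. The two theorems give a complete criterion.

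**Corollary.** *In a biaxial crystal with $\mathcal W=\mathcal W_e(D)+\mathcal W_m(B)$, the zero state is stable if and only if $\mathcal W_3=0$.*

Theorem B does not decide whether the solution first forms a singularity or first reaches amplitude $c_*$. We do not claim that its time bound is optimal.

Let $P_k$ be the Littlewood–Paley multiplier with symbol $\psi(2^{-k}\xi)$, where $\psi\ge0$ is radial.

**Theorem C (dispersive estimates).** *For all $\varepsilon,\mu$, uniformly in $k\in\mathbb Z$ and $t\in\mathbb R$,*

$$
\|S(t)P_kf\|_{L^\infty}\lesssim_p 2^{3k/p}\langle2^kt\rangle^{-1/2}\|f\|_{L^p},\qquad 1\le p<\tfrac43, \tag{2}
$$

$$
\|S(t)P_kf\|_{L^q}\lesssim\big(2^{3k}\langle2^kt\rangle^{-3/4}\big)^{1-2/q}\|f\|_{L^{q'}},\qquad 2\le q\le6. \tag{3}
$$

*In the biaxial case the powers of $t$ are optimal.*

Liess's estimate is (2) with $p=1$. Interpolating it with the energy identity gives (3) with $1/2$ in place of $3/4$. By the usual $TT^*$ argument, (3) also gives $\|S(t)f\|_{L^4_tL^6_x}\lesssim\|f\|_{\dot H^{3/4}}$, which lies outside the range of [SS].

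**Theorem D (the nonlinear decay rate is sharp).** *In the biaxial case there are four velocities $v$, given in normalized coordinates by (9), with the following property. For every solution in Theorem A and every $y\in\mathbb R^3$, the limit*

$$Z_v(y)=\lim_{t\to+\infty}t^{1/2}U(t,tv+y)$$

*exists, and $\|Z_v-L_vU_0\|_{L^\infty}\lesssim\delta^3$. Here $L_v:W^{2,5/4}\to L^\infty$ is a bounded linear operator that does not vanish identically on real divergence free Schwartz fields.*

In particular, $\int_0^\infty\|U\|_{L^\infty}^2\,dt=\infty$ for some arbitrarily small data.

### Idea of the proof

The conical singularities of the characteristic variety cause no loss: they disperse at the rate $t^{-1}$. The slow decay comes from four smooth cones, those of Hamilton's external conical refraction, on each of which the group velocity is constant.

Near such a cone, the kernel of $S(t)$ is $t^{-1/2}$ times the kernel of a *two-dimensional* wave propagator, with one *space* variable playing the role of time. This extra spatial decay gives Theorem C. The cubic term then decays like $t^{-9/8}$ in $L^{4/3}$, which is integrable. Estimate (2) recovers the exact rate $t^{-1/2}$ that the quasilinear energy estimate needs.

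## 2. The linear system

### Normalization

Let $\Gamma=(\det\mu)^{-1/2}\mu^{1/2}O$, where $O\in SO(3)$ diagonalizes $\mu^{1/2}\varepsilon^{-1}\mu^{1/2}$. Replace $E$ by $\Gamma^TE(t,\Gamma x)$ and $D$ by $(\det\Gamma)\Gamma^{-1}D(t,\Gamma x)$, and transform $H,B$ in the same way. This preserves (1), with new energy density

$$(\det\Gamma)\,\mathcal W\big(\Gamma D/\det\Gamma,\ \Gamma B/\det\Gamma\big).$$

All our hypotheses are preserved. We may therefore assume

$$\mu=I,\qquad \varepsilon^{-1}=a=\operatorname{diag}(a_1,a_2,a_3),\qquad 0<a_1\le a_2\le a_3 .$$

Put $M=\operatorname{diag}(a,I)$ and $G(U)=\nabla\mathcal W(U)-MU$. Define the symmetric matrices $C(\xi)=\sum C_j\xi_j$ by $C(\xi)(E,H)=(-\xi\times H,\ \xi\times E)$. The evolution equations become

$$
\partial_tU+\sum_jC_jM\partial_jU=\mathcal N,\qquad \mathcal N=-\sum_jC_j\partial_jG(U). \tag{4}
$$

The field $\mathcal N$ is divergence free.

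### Eigenvalues

The matrix $A(\xi)=C(\xi)M$ is self-adjoint for the inner product defined by $M$. Its range is $\xi^\perp\times\xi^\perp$. Squaring it shows that its nonzero eigenvalues are $\pm\lambda_1,\pm\lambda_2$, where $0<\lambda_1\le\lambda_2$ and the $\lambda_j^2/|\xi|^2$ are the eigenvalues of the quadratic form $a$ restricted to $\xi^\perp$.

Let $\Pi_j^\pm(\xi)$ be the spectral projections. We define $S(t)$ as the Fourier multiplier

$$
\sum_{j,\pm}e^{\mp it\lambda_j(\xi)}\,\Pi_j^\pm(\xi). \tag{5}
$$

In the isotropic case there is only one index $j$. On divergence free fields, $S(t)$ is the linear solution group, and it is uniformly bounded on every $H^s$.

Computing the trace and determinant of $a|_{\xi^\perp}$ gives Fresnel's polynomial. With $\{i,j,k\}=\{1,2,3\}$,

$$
F(\tau,\xi):=(\tau^2-\lambda_1^2)(\tau^2-\lambda_2^2)=\tau^4-\tau^2\sum_i(a_j+a_k)\xi_i^2+|\xi|^2\sum_ia_ja_k\xi_i^2. \tag{6}
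$$

If $a_j=a_k$, the two squared eigenvalues are $a_j|\xi|^2$ and $a_j\xi_i^2+a_i(\xi_j^2+\xi_k^2)$. In a non-isotropic crystal, the lines on which $\lambda_1=\lambda_2$ are called *optic axes*.

## 3. Geometry of the dispersion relation

The geometry of Fresnel's surface goes back to Hamilton and Darboux; see [L2, MS]. We derive the precise form that we need.

**Proposition 1.** *Let $\lambda\in\{\lambda_1,\lambda_2\}$. Every $\xi^0\ne0$ is of one of the following types.*

- **(N)** *$\lambda$ is smooth near $\xi^0$, and its Hessian has rank two.*
- **(H)** *Near $\xi^0$ we have $\lambda=v\cdot\xi+\beta_0Q^2$. Here $\beta_0$ is smooth and positive, and $Q$ is a quadratic form of signature $(2,1)$ with $Q(\xi^0)=0$.*
- **(C)** *Put $n=\xi^0/|\xi^0|$, and let $(r,\theta)$ be polar coordinates for $\eta\in n^\perp$. For small $r$,*
$$\lambda(n+\eta)=\lambda(n)+\zeta\cdot\eta+cr+r^2g(r,\theta).$$
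*Here $\zeta$ and $c\ne0$ are constant, $g$ is smooth up to $r=0$, and $g(0,\theta)\neq0$ for every $\theta$.*

*If the crystal is not biaxial, all points are of type (N). If it is biaxial, type (C) occurs exactly on the optic axes. Type (H) occurs only for $\lambda_1$, with $v$ one of the four vectors (9), and each of these vectors occurs.*

**Proof.** In the non-biaxial case each $\lambda_j$ is the square root of a positive definite quadratic form, so (N) holds. Assume $a_1<a_2<a_3$, and put $L=a_3-a_1$.

*Step 1: curvature.* For $|\omega|=1$ put $u=\lambda_1(\omega)^2$, $w=\lambda_2(\omega)^2$ and $\Delta=w-u$. By interlacing, $a_1\le u\le a_2\le w\le a_3$. With $p(s)=\prod_i(s-a_i)$, formula (6) gives

$$
\sum_i\frac{\omega_i^2}{s-a_i}=\frac{(s-u)(s-w)}{p(s)},\qquad \omega_i^2=\frac{(a_i-u)(a_i-w)}{p'(a_i)}. \tag{7}
$$

Thus $(u,w)$ are coordinates on each open octant of the sphere. Differentiating (7), the round metric is $g_u\,du^2+g_w\,dw^2$, where

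$$g_u=\frac{\Delta}{4p(u)},\qquad g_w=-\frac{\Delta}{4p(w)}.$$

Write $p,p',p''$ for the values at $u$. The relevant Christoffel symbols are

$$\Gamma^u_{uu}=-\frac1{2\Delta}-\frac{p'}{2p},\qquad \Gamma^u_{uw}=\frac1{2\Delta},\qquad \Gamma^u_{ww}=\frac{g_w}{2\Delta g_u}.$$

By homogeneity, the Hessian of $\lambda_1$ on $\omega^\perp$ equals $\nabla^2_{S^2}\sqrt u+\sqrt u\,I$. Its entries in the orthonormal coordinate frame therefore satisfy

$$
\sqrt u\,h_{11}=u-\frac p{u\Delta}+\frac p{\Delta^2}+\frac{p'}\Delta,\qquad \sqrt u\,h_{22}=u-\frac p{\Delta^2},\qquad u\,h_{12}^2=-\frac{p\cdot p(w)}{\Delta^4}.
$$

Let $\kappa_j$ be the determinant of the Hessian of $\lambda_j$ on $\omega^\perp$. Substituting $p(w)=p+p'\Delta+\frac12p''\Delta^2+\Delta^3$, we obtain

$$
u^2\Delta^3\kappa_1=(u\Delta)^3+p'(u\Delta)^2+\tfrac12pp''\,u\Delta+p^2=\prod_{j<k}f_{jk}(u,w),
$$

where

$$f_{jk}(u,w)=u(w-u)+(u-a_j)(u-a_k).$$

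Exchanging $u$ and $w$ gives the formula for $\kappa_2$. By continuity, both formulas hold wherever $\Delta>0$.

Since $f_{12}(u,w)=u(w-a_2)+a_1(a_2-u)$, interlacing gives

$$
f_{12}(u,w),\ f_{23}(u,w)\ge a_1\Delta,\qquad f_{12}(w,u),\ f_{13}(w,u),\ f_{23}(w,u)\le-a_1\Delta .
$$

Hence, off the optic axes, (N) always holds for $\lambda_2$. It holds for $\lambda_1$ unless $f_{13}(u,w)=0$. On the axes $u=w=a_2$, and $f_{13}(a_2,a_2)<0$. Therefore

$$
|\kappa_1|,\ |\kappa_2|\gtrsim\Delta^{-1}\quad\text{near the optic axes}. \tag{8}
$$

*Step 2: the zeros of $f_{13}$.* Consider the four vectors

$$
v=(v_1,0,v_3),\qquad v_1^2=\frac{a_3(a_2-a_1)}L,\qquad v_3^2=\frac{a_1(a_3-a_2)}L. \tag{9}
$$

They satisfy $v_1^2+v_3^2=a_2$ and $v_1^2/a_3+v_3^2/a_1=1$. Put $X=\xi_1^2+\xi_3^2$ and $Y=a_3\xi_1^2+a_1\xi_3^2$. Then

$$
F=a_1a_3\xi_2^4+\big[a_1a_3X+a_2Y-(a_1+a_3)\tau^2\big]\xi_2^2+(a_2X-\tau^2)(Y-\tau^2).
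$$

The linear forms $\ell_1=v_3\xi_1-v_1\xi_3$ and $\ell_2=v_3\xi_1/a_1-v_1\xi_3/a_3$ are independent. For $\tau=v\cdot\xi$, comparison of coefficients gives $a_2X-\tau^2=\ell_1^2$ and $Y-\tau^2=a_1a_3\ell_2^2$, and shows that the square bracket equals $2a_1a_3\ell_1\ell_2$. Thus

$$
F(v\cdot\xi,\xi)=a_1a_3Q(\xi)^2,\qquad Q=\xi_2^2+\ell_1\ell_2, \tag{10}
$$

and $Q$ has signature $(2,1)$.

Suppose $f_{13}(u,w)=0$ at $\omega$. Then $u(w-a_1)=a_3(u-a_1)$ and $u(a_3-w)=a_1(a_3-u)$. By (7) and (9),

$$
|v_1\omega_1|+|v_3\omega_3|=\frac{a_3(u-a_1)+a_1(a_3-u)}{L\sqrt u}=\sqrt u .
$$

So we can choose the signs in (9) to make $v\cdot\omega=\lambda_1(\omega)<\lambda_2(\omega)$. Now (6) and (10) show that $Q(\omega)=0$, and that near the ray through $\omega$,

$$
\lambda_1-v\cdot\xi=\frac{a_1a_3\,Q^2}{(\lambda_1+v\cdot\xi)\big(\lambda_2^2-(v\cdot\xi)^2\big)}.
$$

This is (H).

The function $f_{13}(u,w)$ is negative on the optic axes and equals $a_1(a_3-a_2)>0$ at $\omega=(1,0,0)$. It therefore has a zero. By reflection symmetry, all four vectors $v$ occur.

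*Step 3: the optic axes.* By (7), the axes are spanned by $n=(n_1,0,n_3)$ and $n'=(-n_1,0,n_3)$, where $n_1^2=(a_2-a_1)/L$ and $n_3^2=(a_3-a_2)/L$. Put $\tilde u=(u-a_1)/L$ and $\tilde w=(w-a_1)/L$. Then

$$n_1^2\omega_1^2=\tilde u\tilde w,\qquad n_3^2\omega_3^2=(1-\tilde u)(1-\tilde w).$$

It follows that $(1-(\omega\cdot n)^2)(1-(\omega\cdot n')^2)=(\tilde w-\tilde u)^2$, that is,

$$
\lambda_2^2-\lambda_1^2=L\,|\xi\times n|\,|\xi\times n'|. \tag{11}
$$

By symmetry it suffices to work near $n$. For $\xi=n+\eta$ we have $|\xi\times n|=r$, while $|\xi\times n'|$ is smooth and positive. Also $\lambda_1^2+\lambda_2^2$ is a polynomial. Hence $\lambda_j$ is smooth in $(r,\theta)$. Taylor's formula gives the expansion in (C), with $c\ne0$.

It remains to check $g(0,\theta)\ne0$. For $h=cr+r^2g$,

$$
\det\nabla^2_\eta h=h_{rr}\Big(\frac{h_r}r+\frac{h_{\theta\theta}}{r^2}\Big)-\Big(\partial_r\frac{h_\theta}r\Big)^2=\frac{2c\,g(0,\theta)}r+O(1).
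$$

The Hessian of $\lambda_j$ annihilates $\xi$, so this determinant is comparable to $\kappa_j$. By (8) and (11), $|\kappa_j|\gtrsim1/r$. Hence $g(0,\theta)\ne0$. ∎

**Lemma 2.** *If $\varphi\in C_c^\infty(\mathbb R^3\setminus0)$, then $\varphi\Pi_j^\pm$ is a Fourier multiplier on $L^q$ for $1<q<\infty$.*

**Proof.** The projections are smooth off the optic axes, and smooth on all of $\mathbb R^3\setminus 0$ in the isotropic case. Near an axis, with $k\neq j$,

$$
\Pi_j^\pm=\frac{A(A\pm\lambda_j)(A^2-\lambda_k^2)}{2\lambda_j^2(\lambda_j^2-\lambda_k^2)}.
$$

On the plane $n+n^\perp$, the numerator is smooth in $(r,\theta)$. The denominator is $r^m$ times a smooth nonvanishing function, where $m=1$ in the biaxial case and $m=2$ in the uniaxial case. The quotient is bounded, since it is an $M$-orthogonal projection. It is therefore smooth in $(r,\theta)$, and so $|\partial_\eta^\alpha\Pi_j^\pm|\lesssim|\eta|^{-|\alpha|}$.

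Choose orthonormal coordinates in which the optic axis is a coordinate axis. For $\varphi$ supported near that axis, homogeneity gives $|\xi^\alpha\partial^\alpha(\varphi\Pi_j^\pm)|\lesssim1$ for all $\alpha\in\{0,1\}^3$. This condition implies $L^q$ boundedness by the Marcinkiewicz theorem [St1, Ch. IV]. A partition of unity finishes the proof. ∎

## 4. Proof of Theorem C

We use two standard facts about one-dimensional oscillatory integrals; see [St2, Ch. VIII] and [So, §1.1].

**Van der Corput's lemma.** If $\Phi$ is real and $|\Phi''|\ge c>0$ on an interval, then
$$\Big|\int e^{is\Phi}b\,\Big|\lesssim_c|s|^{-1/2}\big(\|b\|_\infty+\|b'\|_1\big).$$

**Stationary phase with parameters.** Let the real phase $\Psi(\theta,z)$ and the amplitude $\alpha(\theta,z)$ be smooth, with $z$ in a compact set. Here $\theta$ ranges over a circle, or over an interval with $\alpha$ vanishing near its ends. Suppose the critical points in $\theta$ are nondegenerate and form a nonempty finite family of smooth functions $\theta_\nu(z)$. Then for $s\ge0$,

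$$
\int e^{is\Psi}\alpha\,d\theta=\sum_\nu e^{is\Psi(\theta_\nu(z),z)}B_\nu(s,z),\qquad |\partial_s^j\partial_z^\gamma B_\nu|\lesssim\langle s\rangle^{-1/2-j}. \tag{12}
$$

Fix $\lambda\in\{\lambda_1,\lambda_2\}$ and $\xi^0\ne0$. In the next two lemmas $t\ge1$, the function $\varphi$ is smooth and supported in a sufficiently small neighborhood of $\xi^0$, and

$$K_t(x)=\int e^{i(x\cdot\xi-t\lambda(\xi))}\varphi(\xi)\,d\xi .$$

**Lemma 3.** *At points of type (N) or (C), $\|K_t\|_\infty\lesssim t^{-1}$.*

**Proof.** For type (N) this is the standard stationary phase bound in two variables.

For type (C), write $\xi=\rho(n+\eta)$ and fix $\rho\sim1$. With $\tau=\rho t$, it suffices to prove, uniformly in $y\in\mathbb R^2$, that

$$
I=\int e^{i\tau\Phi}\alpha(\eta)\,d\eta=O(\tau^{-1}),\qquad \Phi=y\cdot\eta-cr-r^2g(r,\theta).
$$

Here $\alpha$ lies in a bounded set of smooth functions supported in $r<r_0$, with $r_0$ small.

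Suppose first that $|y|\notin[|c|/2,\,2|c|]$. Then $|\nabla\Phi|\ge|c|/4$ and $|\nabla^2\Phi|\lesssim1/r$. Integrate by parts once. There is no boundary term at $r=0$, so

$$
|I|\le\tau^{-1}\int\Big|\operatorname{div}\frac{\alpha\nabla\Phi}{|\nabla\Phi|^2}\Big|\,d\eta\lesssim\tau^{-1}.
$$

Otherwise write $\Phi=r\Psi$, where $\Psi=|y|\cos(\theta-\theta_0)-c-rg(r,\theta)$. For small $r$, the function $\Psi$ has exactly two critical points $\theta_\pm(r,y)$ in $\theta$, both nondegenerate. Let $\Psi_\pm(r,y)$ be the critical values. By (12),

$$
I=\sum_\pm\int_0^{r_0}e^{i\tau r\Psi_\pm}\,b_\pm(r)\,dr,\qquad b_\pm(r)=rB_\pm(\tau r,r,y).
$$

We have $b_\pm(0)=0$ and $|b_\pm'|\lesssim(\tau r)^{-1/2}$. Hence $\|b_\pm\|_\infty+\|b_\pm'\|_1\lesssim\tau^{-1/2}$. Moreover,

$$\partial_r^2(r\Psi_\pm)=-2g\big(0,\theta_\pm(0,y)\big)+O(r)$$

is bounded away from zero. Van der Corput's lemma supplies a second factor $\tau^{-1/2}$. ∎

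**Lemma 4.** *At points of every type,*

$$
\|K_t\|_{L^q}\lesssim_q t^{-1/2}\quad(q>4),\qquad \|K_t*f\|_{L^6}\lesssim t^{-1/2}\|f\|_{L^{6/5}}. \tag{13}
$$

**Proof.** For types (N) and (C), interpolate Lemma 3 with Plancherel's theorem. This gives the stronger rates $t^{-1+2/q}$ and $t^{-2/3}$.

Consider type (H). Translating $x$ by $tv$ removes the linear part of $\lambda$. After a linear change of variables, $Q=|\xi'|^2-\xi_3^2$ and $\xi^0=(1,0,1)$, where $\xi'=(\xi_1,\xi_2)$. Put $\sigma=\xi_3-|\xi'|$. Then $\beta_0Q^2=\sigma^2\beta(\xi',\sigma)$ with $\beta$ smooth and positive, and

$$
K_t(x)=\int e^{ix'\cdot\xi'}m_{t,x_3}(\xi')\,d\xi',\qquad m_{t,x_3}(\xi')=e^{ix_3|\xi'|}\int e^{i(x_3\sigma-t\sigma^2\beta)}\varphi\,d\sigma .
$$

We claim that

$$
|m_{t,x_3}(\xi')|\lesssim t^{-1/2},\qquad |K_t(x)|\lesssim t^{-1/2}\langle x_3\rangle^{-1/2}. \tag{14}
$$

Let $z=x_3/t$. Fix a small neighborhood of $\xi^0$ on which $\partial_\sigma^2(\sigma^2\beta)\gtrsim1$ and $\partial_{\xi_2}^2|\xi'|\gtrsim1$.

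*The case $|z|\le z_0$, with $z_0$ small.* The phase $z\sigma-\sigma^2\beta$ has a unique critical point $\sigma_c(z,\xi')$, and $\sigma_c(0,\xi')=0$. The critical value vanishes at $z=0$, and its $z$-derivative is $\sigma_c$. It therefore equals $z^2\gamma(z,\xi')$ with $\gamma$ smooth. By (12),

$$
m_{t,x_3}=e^{ix_3(|\xi'|+z\gamma(z,\xi'))}B(t,z,\xi'),\qquad |B|+|\nabla_{\xi'}B|\lesssim t^{-1/2}.
$$

If $z_0$ is small enough, then $\partial_{\xi_2}^2(|\xi'|+z\gamma)\gtrsim1$. Van der Corput's lemma in $\xi_2$ gives (14).

*The case $|z|>z_0$.* Having fixed $z_0$, take the support of $\varphi$ so small that $|\partial_\sigma(\sigma^2\beta)|\le z_0/2$ on it. One integration by parts in $\sigma$ gives

$$|m_{t,x_3}|\lesssim|x_3|^{-1}\lesssim t^{-1/2}\langle x_3\rangle^{-1/2}.$$

This completes the proof of (14).

By Plancherel's theorem, $\|K_t(\cdot,x_3)\|_{L^2(\mathbb R^2)}\lesssim t^{-1/2}$. Therefore

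$$
\int|K_t|^q\,dx\lesssim t^{-q/2}\int\langle x_3\rangle^{-(q-2)/2}\,dx_3\lesssim t^{-q/2}\qquad(q>4).
$$

For the second estimate we use the slicing argument familiar from the Stein–Tomas theorem. By (14), convolution on $\mathbb R^2$ with $K_t(\cdot,x_3)$ has $L^2\to L^2$ norm $\lesssim t^{-1/2}$ and $L^1\to L^\infty$ norm $\lesssim t^{-1/2}|x_3|^{-1/2}$. Interpolation and Minkowski's inequality give

$$
\|(K_t*f)(\cdot,x_3)\|_{L^6}\lesssim t^{-1/2}\int|x_3-y_3|^{-1/3}\,\|f(\cdot,y_3)\|_{L^{6/5}}\,dy_3 .
$$

By the Hardy–Littlewood–Sobolev inequality, convolution with $|x_3|^{-1/3}$ maps $L^{6/5}(\mathbb R)$ to $L^6(\mathbb R)$. This proves (13). ∎

**Proof of Theorem C.** By scaling we may take $k=0$. For $|t|\le1$, use Bernstein's inequality and Plancherel's theorem.

For $|t|\ge1$, a finite partition of unity and complex conjugation give (13) for the kernels of $e^{\mp it\lambda_j}\psi$. By Lemma 2, the same bounds hold for the kernel of $S(t)P_0$ when $q<\infty$. Bernstein's inequality covers $q=\infty$. Young's inequality now gives (2). The second bound in (13) is (3) for $q=6$, and interpolation with $q=2$ gives the remaining cases.

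To see that (3) is optimal, take a point $\xi^0$ of type (H) with $\psi(\xi^0)>0$, and use the coordinates of Lemma 4. Let $\hat f=\varphi_t\mathbf r$, where $\mathbf r\ne0$ lies in the range of $\Pi_1^+(\xi^0)$. Here $\varphi_t\ge0$ is a bump function centered at $\xi^0$, with widths $c$, $ct^{-1/4}$, $ct^{-1/2}$ in the variables $\xi_1$, $\xi_2$, $\xi_3-\xi_1$.

For small $c$, the phase $t\sigma^2\beta$ is small on the support of $\varphi_t$. So $|\Pi_1^+S(t)P_0f|\gtrsim t^{-3/4}$ on a set of measure $\gtrsim t^{3/4}$, while $\|f\|_{q'}\lesssim t^{-3/(4q)}$. By Lemma 2, the operator norm in (3) is $\gtrsim t^{-\frac34(1-2/q)}$. Optimality of (2) is proved in Section 6. ∎

Take $p=5/4$ in (2) and $q=4$ in (3). The constants are at most $2^{19k/10}|t|^{-1/2}$ and $2^{9k/8}|t|^{-3/8}$ respectively. Summing over $k$ gives

$$
\|S(t)f\|_{L^\infty}\lesssim|t|^{-1/2}\|f\|_{W^{2,5/4}},\qquad \|S(t)f\|_{L^4}\lesssim|t|^{-3/8}\|f\|_{W^{2,4/3}}. \tag{15}
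$$

## 5. Proof of Theorem A

Now $G(U)=O(|U|^3)$. Near $U=0$, the system is symmetric hyperbolic with symmetrizer $\mathcal W''(U)$. By [K] it has a unique local $H^{12}$ solution, which continues as long as its $H^{12}$ norm stays bounded and its $L^\infty$ norm stays small. The divergence constraints are propagated.

We treat $t\ge0$; negative times are handled in the same way. Set

$$
X=X(T)=\sup_{0\le t\le T}\Big(\langle t\rangle^{1/2}\|U\|_{W^{1,\infty}}+\langle t\rangle^{3/8}\|U\|_{W^{2,4}}+\langle t\rangle^{-1/200}\|U\|_{H^{12}}\Big).
$$

We show that, if $X$ is below a small fixed constant, then

$$X\lesssim\delta+X^3, \tag{16}$$

uniformly in $T$.

**Step 1: energy.** For $1\le|\alpha|\le12$, put $U_\alpha=\partial^\alpha U$ and $R_\alpha=\partial^\alpha G(U)-G'(U)U_\alpha$. Then

$$
\partial_tU_\alpha+\sum_jC_j\partial_j\big(\mathcal W''(U)U_\alpha\big)=-\sum_jC_j\partial_jR_\alpha .
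$$

Each term of $\partial_jR_\alpha$ has the form $G^{(m)}(U)(\partial^{\beta_1}U,\dots,\partial^{\beta_m}U)$, with $m\ge2$, all $|\beta_i|\ge1$, and $\sum|\beta_i|=|\alpha|+1$. By the Gagliardo–Nirenberg inequality, its $L^2$ norm is

$$\lesssim\|G^{(m)}(U)\|_\infty\|\nabla U\|_\infty^{m-1}\|U\|_{H^{12}}\lesssim\|U\|_{W^{1,\infty}}^2\|U\|_{H^{12}}.$$

For $m=2$ we used $G''(U)=O(|U|)$. For the same reason, $|\partial_t\mathcal W''(U)|\lesssim\|U\|^2_{W^{1,\infty}}$.

Pair the equation with $\mathcal W''(U)U_\alpha$, after the usual regularization. The principal term integrates to zero because each $C_j$ is symmetric. Also $\int\mathcal W(U)\,dx$ is conserved. Hence

$$
\mathcal E=\int\mathcal W(U)\,dx+\sum_{1\le|\alpha|\le12}\int U_\alpha\cdot\mathcal W''(U)U_\alpha\,dx\ \sim\ \|U\|_{H^{12}}^2
$$

satisfies $\mathcal E'\lesssim X^2\langle t\rangle^{-1}\mathcal E$. For small $X$ this gives

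$$
\|U(t)\|_{H^{12}}\lesssim\delta\langle t\rangle^{CX^2}\le\delta\langle t\rangle^{1/200}. \tag{17}
$$

**Step 2: the nonlinearity.** Write $G(U)=\sum g_{ijk}(U)U_iU_jU_k$ with smooth $g_{ijk}$. We have

$$\|U\|_{W^{5,\infty}}\lesssim\|U\|_\infty^{1/2}\|U\|_{W^{10,\infty}}^{1/2}\lesssim X.$$

So multiplication by $g_{ijk}(U)$ is uniformly bounded on $W^{m,p}$ for $m\le5$. The Leibniz rule and the Gagliardo–Nirenberg inequality then give

$$
\|G(U)\|_{W^{4,5/4}}\lesssim\|U\|_{L^4}^2\|U\|_{W^{4,10/3}},\qquad \|G(U)\|_{W^{5,4/3}}\lesssim\|U\|_{L^4}^2\|U\|_{W^{5,4}}.
$$

Complex interpolation, together with the embedding of $H^{12}$ in the Bessel potential space $H^{45/4,4}$, gives

$$
\|U\|_{W^{4,10/3}}\lesssim\|U\|_{W^{2,4}}^{4/5}\|U\|_{H^{12}}^{1/5},\qquad \|U\|_{W^{5,4}}\lesssim\|U\|_{W^{2,4}}^{25/37}\|U\|_{H^{12}}^{12/37}.
$$

The resulting decay exponents are $\frac3{10}-\frac1{1000}$ and $\frac{75}{296}-\frac{12}{7400}$. Both exceed $\frac14+\nu$, where $\nu=10^{-3}$. Since $\|U\|_{L^4}^2\le X^2\langle t\rangle^{-3/4}$, we conclude that

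$$
\|\mathcal N(t)\|_{W^{3,5/4}}+\|\mathcal N(t)\|_{W^{4,4/3}}\lesssim X^3\langle t\rangle^{-1-\nu}. \tag{18}
$$

**Step 3: decay.** Both $U_0$ and $\mathcal N$ are divergence free, so

$$
U(t)=S(t)U_0+\int_0^tS(t-s)\mathcal N(s)\,ds. \tag{19}
$$

Interpolating between $W^{3,5/4}$ and $H^{12}$, with weight $1/6$ on the latter, gives $\|U_0\|_{W^{4,4/3}}\lesssim\delta$. Estimate the first term of (19) by (15) when $t\ge1$, and by Sobolev embedding when $t\le1$. For the integral, use (15), (18) and

$$\int_0^t(t-s)^{-b}\langle s\rangle^{-1-\nu}\,ds\lesssim\langle t\rangle^{-b}\qquad(0<b<1).$$

We obtain

$$\langle t\rangle^{1/2}\|U\|_{W^{1,\infty}}+\langle t\rangle^{3/8}\|U\|_{W^{2,4}}\lesssim\delta+X^3.$$

Together with (17), this proves (16).

The function $X(T)$ is continuous and $X(0)\lesssim\delta$. For small $\delta_0$, it follows that $X\lesssim\delta$ throughout the interval of existence. So the solution is global and satisfies the stated bounds.

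**Step 4: scattering.** Put $V(t)=S(-t)U(t)$. Then

$$\|V'(t)\|_{L^2}\lesssim\|\mathcal N\|_{L^2}\lesssim\|\nabla U\|_\infty\|U\|_{L^4}^2\lesssim\delta^3\langle t\rangle^{-5/4}.$$

For $1\le t\le t'\le2t$, interpolation with (17) gives

$$\|V(t')-V(t)\|_{H^{11}}\lesssim\delta\,t^{-1/48+1/200}.$$

This is summable over dyadic $t$, so $V(t)$ converges in $H^{11}$. ∎

## 6. Proof of Theorem D

Fix $v$ in (9), and define $\mathcal L_tf(y)=t^{1/2}(S(t)f)(tv+y)$. By (15), the maps $\mathcal L_t:W^{2,5/4}\to C_b$ are uniformly bounded.

**The linear limit.** We claim that $L_vf(y)=\lim_{t\to\infty}\mathcal L_tf(y)$ exists for all $f$ and $y$. It suffices to prove this for a dense set of $f$.

We take $\hat f\in C_c^\infty$ supported off the optic axes. Such $f$ are dense. Indeed, the part of a Schwartz function with frequencies within distance $h$ of a line has $W^{2,5/4}$ norm $O(h^{2/5})$, by Young's inequality in the two transverse variables.

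After a partition of unity, $(S(t)f)(tv+y)$ is a finite sum of integrals

$$\int e^{iy\cdot\xi}\,e^{it(v\cdot\xi\mp\lambda_j)}\,\varphi\,\Pi_j^\pm\hat f\,d\xi$$

with smooth amplitudes of small support. Those of type (N) are $O(t^{-1})$.

For a piece of type (H) with velocity $v'$, the phase is $(v\mp v')\cdot\xi\mp\sigma^2\beta$. If $v\mp v'\ne0$, this phase has no critical point on the support, and the integral decays rapidly. If $v\mp v'=0$, stationary phase in $\sigma$ shows that $t^{1/2}$ times the integral converges to a nonzero constant multiple of

$$
\int\Big(\beta^{-1/2}e^{iy\cdot\xi}\,\varphi\,\Pi_1^\pm\hat f\Big)\Big|_{\sigma=0}\,d\xi'. \tag{20}
$$

This proves the claim.

**The limit is nonzero.** Take a point $\xi^0$ of type (H) with velocity $v$ and $\psi(\xi^0)>0$. Take $\mathbf r\neq0$ in the range of $\Pi_1^+(\xi^0)$. Let $\hat f=\varphi_0\Pi_1^+\mathbf r$, where $\varphi_0\ge0$ has small support and $\varphi_0(\xi^0)>0$.

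Then $f$ is a divergence free Schwartz field, and (20) shows that $L_vf(0)\ne0$. So $L_v$ is nonzero on $\operatorname{Re}f$ or on $\operatorname{Im}f$. The same computation gives $L_vP_0f(0)\ne0$, which proves that the power of $t$ in (2) is optimal.

**The nonlinear limit.** By (19),

$$
t^{1/2}U(t,tv+y)=\mathcal L_tU_0(y)+\int_0^t\Big(\frac t{t-s}\Big)^{1/2}\big(\mathcal L_{t-s}\mathcal N(s)\big)(y+sv)\,ds .
$$

By (18), the range $s>t/2$ contributes $O(\delta^3t^{-\nu})$. On $s\le t/2$, dominated convergence applies. Thus

$$
Z_v(y)=L_vU_0(y)+\int_0^\infty\big(L_v\mathcal N(s)\big)(y+sv)\,ds,
$$

and the last integral is $O(\delta^3)$ uniformly in $y$. ∎

## 7. Proof of Theorem B

We use weighted averages, in the spirit of Sideris [Si] and Yordanov and Zhang [YZ]. Subtracting a large multiple of the energy makes the resulting quadratic term positive definite.

**Step 1: some fastest wave is genuinely nonlinear.** We claim that there are a unit vector $\omega$ off the optic axes and a vector $\mathbf r$ such that

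$$A(\omega)\mathbf r=\lambda_2(\omega)\mathbf r,\qquad \mathcal W_3(\mathbf r)>0.$$

The eigenvectors for $\lambda_2(\omega)$ are the vectors $(d,b)$, where $d$ is an eigenvector of $a|_{\omega^\perp}$ for the larger eigenvalue $w$, and $b=\lambda_2\,\omega\times d$. Replacing $\omega$ by $-\omega$ replaces $(d,b)$ by $(d,-b)$. Since $\mathcal W_3$ is odd, failure of the claim would give $T_e(d)=T_m(b)=0$ for all such pairs.

Let $e$ be a unit vector that is not an eigenvector of $a$, and choose $\omega$ parallel to $ae-(e\cdot ae)e$. Then $e$ is an eigenvector of $a|_{\omega^\perp}$ with eigenvalue $e\cdot ae$. Recall that $u\le a_2\le w$.

- If $e\cdot ae>a_2$, this eigenvalue is $w>u$, and $e$ is parallel to $d$.
- If $e\cdot ae<a_2$, this eigenvalue is $u<w$, and $e$ is parallel to $b$.

Each case occurs on a nonempty open set of $e$. So failure of the claim forces $T_e=T_m=0$, a contradiction.

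Fix such $\omega$ and $\mathbf r=(d,b)$, and write $\lambda=\lambda_2(\omega)$. Let $f=(\operatorname{curl}(\phi b),0)$, where $\phi\ge0$ is a nonzero smooth function supported in $|x|\le R$. Since $\omega\times ad=\lambda b$, integration by parts gives

$$
m_0:=\int e^{x\cdot\omega}\,M\mathbf r\cdot f\,dx=\lambda|b|^2\int e^{x\cdot\omega}\phi\,dx>0 .
$$

Let $U$ be a solution as in the theorem, and put $\Theta=e^{x\cdot\omega-\lambda t}$.

**Step 2: the support.** We show that

$$
\operatorname{supp}U(t)\subset\Omega_t:=\{x:\ x\cdot\xi\le R|\xi|+t\lambda_2(\xi)\text{ for all }\xi\},\qquad \int_{\Omega_t}\Theta\,dx\lesssim1+t. \tag{21}
$$

Let $\chi$ be smooth and nondecreasing, zero on $(-\infty,0]$, positive on $(0,\infty)$, and equal to $1$ on $[1,\infty)$. For $|\xi|=1$ put

$$I(t)=\int\chi\big(x\cdot\xi-t\lambda_2(\xi)-R\big)\,U\cdot MU\,dx.$$

Differentiate using (4). The terms containing $\chi'$ are nonpositive, because $M(\lambda_2(\xi)-A(\xi))\ge0$. Also $|\mathcal N|\lesssim|U||\nabla U|$. Hence $I'\lesssim\|\nabla U\|_\infty I$. Since $I(0)=0$ and $\nabla U$ is bounded on $[0,T]$, we get $I\equiv0$. This proves the inclusion.

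Now write $x\in\Omega_t$ as $x=t\nabla\lambda_2(\omega)+(R-s)\omega+y$ with $y\perp\omega$. By Euler's identity $\Theta=e^{R-s}$, and taking $\xi=\omega$ shows that $s\ge0$. For small $\eta\perp\omega$, taking $\xi=\omega+\eta$ gives

$$y\cdot\eta\le s+R+Ct|\eta|^2.$$

Choose $\eta$ in the direction of $y$, with length a small multiple of $(1+t)^{-1/2}$. Then $|y|\lesssim(1+t)^{1/2}(1+s)$. Integrating in $y$ and $s$ proves (21).

**Step 3: a Riccati inequality.** Put $V=\nabla\mathcal W(U)$. We have

$$\partial_tU+\sum_jC_j\partial_jV=0,\qquad \partial_t\mathcal W(U)+\tfrac12\sum_j\partial_j(V\cdot C_jV)=0.$$

Since $C(\omega)M\mathbf r=\lambda\mathbf r$, integration by parts gives

$$
\frac d{dt}\int\Theta\,M\mathbf r\cdot U=\lambda\int\Theta\,\mathbf r\cdot G(U)=\int\Theta\,\big(q_1(U)+O(|U|^3)\big),
$$

$$
\frac d{dt}\int\Theta\,\mathcal W(U)=\int\Theta\,\big(\tfrac12V\cdot C(\omega)V-\lambda\mathcal W(U)\big)=-\int\Theta\,\big(q_0(U)+O(|U|^3)\big),
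$$

where

$$q_1(U)=\lambda\,\mathbf r\cdot\nabla\mathcal W_3(U),\qquad q_0(U)=\tfrac12U\cdot M\big(\lambda-A(\omega)\big)U .$$

The eigenvalue $\lambda$ is the largest one and is simple. So the quadratic form $q_0$ is nonnegative and vanishes exactly on $\mathbb R\mathbf r$. On that line $q_1$ is positive definite, since $q_1(\mathbf r)=3\lambda\mathcal W_3(\mathbf r)>0$. By compactness of the unit sphere, $q_1+\Lambda q_0$ is positive definite for some large $\Lambda$.

Fix this $\Lambda$, and set

$$J(t)=\int\Theta\,\big(M\mathbf r\cdot U-\Lambda\mathcal W(U)\big)\,dx .$$

If $c_*$ is small, then $\mathcal W(U)\ge0$ and the cubic errors can be absorbed. Thus

$$J'\gtrsim\int\Theta|U|^2\,dx.$$

For small $\delta$ we have $J(0)=m_0\delta-O(\delta^2)\ge m_0\delta/2$, so $J$ stays positive. By the Cauchy–Schwarz inequality and (21),

$$
J^2\le\Big(\int\Theta\,M\mathbf r\cdot U\Big)^2\lesssim(1+t)\int\Theta|U|^2\lesssim(1+t)J' .
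$$

Integrating gives $\log(1+T)\lesssim1/J(0)\lesssim1/\delta$. ∎
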